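\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fav}{\mathrm{Fav}}
\newcommand{\restr}{\,\llcorner\,}

\title[Integral geometric measures and analytic capacity]{Integral geometric measures with arbitrary gauge, and analytic capacity without slicing conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

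\begin{abstract}
Tasso proved that a set is rectifiable, up to a null set, if its integral geometric measure for a superlinear gauge is finite. We remove the growth assumption and compute this measure exactly, for every Orlicz gauge and every Borel set. In the plane we then drop all assumptions on the slices of the set. We prove that a compact set has positive analytic capacity if it carries a measure whose projected densities have integrable \emph{logarithm} on an interval of directions, or on a Beurling--Carleson set of directions. This replaces the $L^2$ condition of Chang and Tolsa by a logarithmic one, and it gives their inequality with the same dependence on the interval as for Favard length. The proof rests on holomorphic interpolation in the slope of the projection. The open half of Vitushkin's conjecture is not settled.
\end{abstract}

\maketitle

\textbf{Keywords:} Integral geometric measure, Favard length, Vitushkin's conjecture, Menger curvature, complex interpolation

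\section{Introduction}

Crofton's formula recovers the length of a curve by counting how often it meets a random line. For a Borel set $B\subset\R^n$ and $0<m<n$, the same count defines the integral geometric measure
\begin{equation}\label{e:I1}
\cI^m_1(B)=\int_{\Gr(n,m)}\mu_V(B)\,d\gamma_{n,m}(V),\qquad
\mu_V(B):=\int_V\#\big(B\cap\pi_V^{-1}(y)\big)\,d\cH^m(y).
\end{equation}
Here $\pi_V$ is the orthogonal projection onto $V$, and $\gamma_{n,m}$ is the invariant probability measure on the Grassmannian.

Federer \cite[2.10.5]{Fed} placed $\cI^m_1$ in a family indexed by an exponent, which Tasso \cite{Tas1} enlarged as follows. An \emph{Orlicz function} is a convex $\Phi\colon[0,\infty)\to[0,\infty)$ that vanishes only at $0$. Its Luxemburg norm is $\|g\|_\Phi=\inf\{c>0:\int\Phi(|g|/c)\,d\gamma_{n,m}\le1\}$. Carath\'eodory's construction with Borel coverings, applied to the gauge
\[
\Fav_\Phi(B):=\big\|V\mapsto\cH^m(\pi_VB)\big\|_\Phi ,
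\]
produces a Borel measure $\cI^m_\Phi$. For $\Phi(t)=t$ the gauge is the Favard length $\Fav$, and the measure is \eqref{e:I1}. Federer's problem \cite[3.3.16]{Fed} becomes
\[
\textbf{Federer (Q.1)}:\quad\emph{How does $\cI^m_\Phi$ depend on $\Phi$?}
\]
Mattila \cite{Mat1} constructed a purely unrectifiable compact planar set with $0<\cI^1_1<\infty$. The main theorem of \cite{Tas1} excludes such sets for $\Phi(t)=t^p$ with $p>1$, and for every superlinear $\Phi$: a set of finite $\cI^m_\Phi$ measure is then countably $m$-rectifiable up to a null set.

That theorem has two restrictions. The gauge must be superlinear, and the finiteness of the measure forces almost every slice $B\cap\pi_V^{-1}(y)$ to be finite. We remove the first restriction in all dimensions. In the plane we also work without the second, and there finite curvature takes the place of rectifiability.

\subsection{An answer to (Q.1) for every gauge}
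Let $J_W(V)$ be the Jacobian of $\pi_V$ on an $m$-plane $W$, and set
\[
a_\Phi:=\lim_{t\to\infty}\frac{\Phi(t)}t\in(0,\infty],\qquad \beta_\Phi:=\|J_W\|_\Phi .
\]
By invariance, $\beta_\Phi$ does not depend on $W$.

\begin{theorem}\label{t:gauge}
Let $E\subset\R^n$ be a Borel set. If $\cI^m_1(E)=\infty$, then $\cI^m_\Phi(E)=\infty$ for every Orlicz function $\Phi$. Otherwise there is a countably $m$-rectifiable Borel set $R\subset E$ such that, for every Orlicz function $\Phi$ and every Borel set $B\subset E$,
\begin{equation}\label{e:gauge}
\cI^m_\Phi(B)=\beta_\Phi\,\cH^m(B\cap R)+a_\Phi\,\cI^m_1(B\setminus R),
\end{equation}
with the convention $\infty\cdot0=0$.
\end{theorem}

The theorem of \cite{Tas1} is the case $a_\Phi=\infty$. Formula \eqref{e:gauge} also shows that any single nonlinear gauge determines the size of the unrectifiable part (Remark \ref{r:nonlinear}). It resembles the Goffman--Serrin formula for convex functions of measures \cite{GS}. We deduce it by a short argument from Tasso's extension of the Besicovitch--Federer theorem. The main new method of this paper is needed for the results that follow.

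\subsection{Vitushkin's conjecture}
The analytic capacity $\gamma(K)$ of a compact set $K\subset\C$ is the supremum of $|f'(\infty)|$ over holomorphic $f\colon\C\setminus K\to\C$ with $|f|\le1$. Vitushkin conjectured that $\gamma(K)>0$ exactly when $\Fav(K)>0$. This holds for sets of $\sigma$-finite length \cite{Cal,Dav,Tol1} and fails in general \cite{Mat2,JM}. One implication remains open (see \cite{Tol2,CDD} for recent accounts):
\[
\textbf{Vitushkin (Q.2)}:\quad\emph{Does $\Fav(K)>0$ imply $\gamma(K)>0$?}
\]

\emph{Multi-scale results.} D\k{a}browski \cite{Dab}, building on \cite{Orp,DV}, proved that $\gamma(K)>0$ if $\Fav(K\cap B_r(x))\ge cr$ at every point of $K$ and every scale below its diameter. For sets with $\cI^1_1(K)<\infty$, a weaker condition along a sequence of scales suffices \cite[Theorem 1.2]{Tas1}.

\emph{Single-scale results.} Write $\pi_\theta(x)=x\cdot(\cos\theta,\sin\theta)$. Chang and Tolsa \cite{CT} proved that
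\begin{equation}\label{e:CT}
\gamma(K)\ge c_I\,\frac{\mu(K)^2}{\int_I\|\pi_{\theta\sharp}\mu\|_2^2\,d\theta}
\end{equation}
for every measure $\mu$ on $K$ and every interval $I$, with $c_I>0$ depending on $|I|$. Tasso showed that it is enough for $\pi_{\theta\sharp}\mu$ to be non-singular in a positive measure set of directions, provided that the slices are finite \cite[Corollary 1.4]{Tas1} or, more generally, that the conditional measures on lines are atomic \cite{Tas2}. To our knowledge, \eqref{e:CT} is the best single-scale criterion with no slicing assumption.

\subsection*{New results toward Vitushkin's conjecture}
For a finite measure $\mu$ in the plane, let
\[
\rho_\mu(x,\theta):=\limsup_{r\to0}\frac{\mu(\{z:|\pi_\theta(z-x)|<r\})}{2r}\in[0,\infty]
\]
be the density of $\pi_{\theta\sharp}\mu$ at $\pi_\theta(x)$. We call a compact set $\Lambda\subset\R$ a \emph{Beurling--Carleson set} if it has positive measure and its bounded complementary intervals $J$ satisfy $\sum|J|\log^+(1/|J|)<\infty$. Compact intervals are examples, and so are many fat Cantor sets.

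\begin{theorem}\label{t:log}
Let $\mu$ be a finite measure on a compact set $K\subset\C$, let $\Lambda$ be a Beurling--Carleson set, and let
\[
E_\Lambda:=\Big\{x\in K:\int_\Lambda\log^+\rho_\mu(x,\theta)\,d\theta<\infty\Big\}.
\]
There is a Borel function $b\ge0$, positive on $E_\Lambda$, such that $b\mu$ has linear growth and finite Menger curvature. If $\mu(E_\Lambda)>0$, then $\gamma(K)>0$.
\end{theorem}

The set $E_\Lambda$ has full measure if the projections have densities $\rho_\theta$ with $\int_\Lambda\int\rho_\theta\log^+\rho_\theta\,du\,d\theta<\infty$. By Jensen's inequality, this holds whenever
\[
\int_\Lambda\log^+\|\pi_{\theta\sharp}\mu\|_q\,d\theta<\infty\quad\text{for some }q>1 .
\]
So the square in \eqref{e:CT} may be replaced by a logarithm, the exponent $2$ by any $q>1$, and the interval by a nowhere dense set. For intervals we have a quantitative form.

\begin{theorem}\label{t:GM}
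There are absolute constants $c,C_0>0$ with the following property. Each interval $I$ with $0<|I|\le\pi/2$ carries a probability measure $w_I\le C_0|I|^{-1}\cL^1\restr I$ such that
\begin{equation}\label{e:GM}
\gamma(K)\ge c\,|I|\int_K\exp\Big(\int_I\log\frac1{\rho_\mu(x,\theta)}\,dw_I(\theta)\Big)\,d\mu(x)
\end{equation}
for every compact set $K\subset\C$ and every finite measure $\mu$ on $K$. In particular, \eqref{e:CT} holds with $c_I=(c/C_0)|I|^2$.
\end{theorem}

Favard length obeys the elementary bound
\begin{equation}\label{e:AM}
\Fav(K)\ge \frac{|I|}{\pi C_0}\int_K\Big(\int_I\frac1{\rho_\mu(x,\theta)}\,dw_I(\theta)\Big)\,d\mu(x),
\end{equation}
which follows from \eqref{e:dens} below. Thus the conjectured inequality $\gamma\ge c\,\Fav$ predicts the arithmetic mean of $1/\rho_\mu$ over directions, \eqref{e:CT} corresponds to the harmonic mean, and \eqref{e:GM} reaches the geometric mean. The factor $|I|^2$ is the one with which Favard length satisfies \eqref{e:CT}; see the introduction of \cite{CT}.

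Theorem \ref{t:GM} also gives a quantitative companion to the planar case of Tasso's rectifiability theorem.

\begin{corollary}\label{c:entropy}
Let $K\subset\C$ be compact, with $0<\cI^1_\Phi(K)<\infty$ for some superlinear $\Phi$, and let $N(\theta,u)=\#(K\cap\pi_\theta^{-1}(u))$. Then, with absolute constants and integrals over $[0,\pi)\times\R$,
\[
\gamma(K)\ge c\,\cI^1_1(K)\,e^{-C\,\mathrm{Ent}(K)},\qquad \mathrm{Ent}(K):=\frac{\iint N\log N}{\iint N}.
\]
\end{corollary}

Our last result assumes no integrability, no regularity of the set of directions, and nothing about slices. Let $K(r)$ be the closed $r$-neighbourhood of $K$.

\begin{theorem}\label{t:nbhd}
Let $\mu$ be a finite measure on a compact set $K\subset\C$, and suppose that $\pi_{\theta\sharp}\mu$ is not singular for a set of $\theta$ of positive measure. Then for every $\varepsilon>0$ there is $c_\varepsilon=c_\varepsilon(\mu)>0$ such that
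\[
\gamma(K(r))\ge c_\varepsilon\big(\log\tfrac1r\big)^{-\varepsilon},\qquad 0<r<\tfrac12 .
\]
\end{theorem}

In contrapositive form, this is a Besicovitch-type projection theorem that applies to sets of non-$\sigma$-finite length; see Remark \ref{r:cantor}.

\medskip
\textbf{Remaining difficulties.} We do not answer (Q.2), nor do we reach $\varepsilon=0$ in Theorem \ref{t:nbhd}. A geometric mean vanishes as soon as a positive proportion of the directions is bad, and our method can discard bad directions only by restricting to a Beurling--Carleson set. Theorem \ref{t:log} therefore does not contain the criteria of \cite{Tas1,Tas2}, which allow arbitrary sets of directions but need atomic slices. It also says nothing about Mattila's set, on which every measure projects singularly.

\medskip
\textbf{Novelties of the method.} The proof of \eqref{e:CT} uses conical energies and a corona decomposition. We use neither. Instead we join projections to the Cauchy kernel by the holomorphic family
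\[
P_\lambda(x,y)=x+\lambda y,\qquad \operatorname{Im}\lambda\ge0 .
\]
At $\lambda=i$, the kernel $1/P_\lambda$ is the Cauchy kernel. At a real $\lambda$, the associated operator is controlled by a single projection. At any non-real $\lambda$, positivity of curvature bounds it by a multiple of its value at $i$. Interpolation on a suitable domain then gives an inequality in which the unknown curvature appears on the right with a power less than one.

The individual tools are classical. Complex slopes are used in tomography \cite{ABK,Nov}, and analytic weights in interpolation go back to Stein \cite{Ste}. Uniqueness arguments over Beurling--Carleson sets are due to Carleson and Khrushchev \cite{Car,Khr}. The use of curvature for the Cauchy integral is due to Melnikov and Verdera \cite{Mel,MV}.

\subsection{The central result and plan of the paper}
All our planar results follow from Theorem \ref{t:central}: if each member of a family of measures has a bounded projection in its own direction, then the geometric mean of the family has finite curvature. Section \ref{s:prelim} collects preliminaries, Section \ref{s:slope} studies the kernels $1/P_\lambda$, and Section \ref{s:central} proves the central theorem. Section \ref{s:federer} proves Theorem \ref{t:gauge}, and Section \ref{s:vit} contains the applications to (Q.2). A harmonic measure estimate is deferred to the appendix.

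\section{Some preliminary tools}\label{s:prelim}

\subsection{Measures and projections}
Measures are positive and Borel. We use the differentiation theory in \cite[Chapter 2]{Mat3}. If $\sigma$ is a finite measure on $\R^m$, the set where its upper Lebesgue density is infinite is Lebesgue null and carries the singular part of $\sigma$. Off that set, $\sigma$ equals its density times $\cL^m$.

The function $\rho_\mu$ is Borel, and for each $\theta$ it is positive $\mu$-a.e. If $\mu$ is carried by a compact set $K$, then
\begin{equation}\label{e:dens}
\pi_{\theta\sharp}\big(\rho_\mu(\cdot,\theta)^{-1}\mu\big)\le\cL^1\restr\pi_\theta(K).
\end{equation}
We call a Borel function $f\colon\R^2\times\Lambda\to[0,\infty)$ \emph{admissible for $\mu$ on $\Lambda$} if $\pi_{\theta\sharp}(f(\cdot,\theta)\mu)\le\cL^1$ for a.e.\ $\theta\in\Lambda$. For $|\theta|<\pi/2$ we have $\pi_\theta=\cos\theta\,P_{\tan\theta}$, and hence
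\begin{equation}\label{e:slope}
\pi_{\theta\sharp}\sigma\le\cL^1\quad\Longrightarrow\quad (P_{\tan\theta})_\sharp\sigma\le\cL^1 .
\end{equation}

The following result is used only for Theorem \ref{t:gauge} and Corollary \ref{c:entropy}.

\begin{theorem}[{\cite[Theorem 1.3]{Tas1}}]\label{t:tasso}
Let $E\subset\R^n$ be a Borel set that meets almost every affine $(n-m)$-plane in finitely many points. There is a countably $m$-rectifiable Borel set $R$ such that, for every finite measure $\nu$ carried by $E\setminus R$, we have $\pi_{V\sharp}\nu\perp\cH^m$ for $\gamma_{n,m}$-a.e.\ $V$.
\end{theorem}

\subsection{Curvature and analytic capacity}
We identify $\R^2$ with $\C$. The Menger curvature of three distinct points is
\[
c(z_1,z_2,z_3)=\frac{4\,\mathrm{Area}(z_1,z_2,z_3)}{|z_1-z_2||z_2-z_3||z_3-z_1|}.
\]
We set $c=0$ when two points coincide, so that $c$ is lower semicontinuous. The curvature of a measure is $c^2(\sigma)=\iiint c^2\,d\sigma\,d\sigma\,d\sigma$. If $T$ is an invertible real-linear map with smallest singular value $s_T$, then
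\begin{equation}\label{e:distort}
c(Tz_1,Tz_2,Tz_3)\le|\det T|\,s_T^{-3}\,c(z_1,z_2,z_3).
\end{equation}
Melnikov's identity \cite{Mel} says that $c(z_1,z_2,z_3)^2$ is the sum of $\big[(z_1-z_2)\overline{(z_1-z_3)}\big]^{-1}$ over the six permutations of the points. If $\sigma$ has compact support and bounded density with respect to $\cL^2$, each term is absolutely integrable, and therefore
\begin{equation}\label{e:melnikov}
\int\Big|\int\frac{d\sigma(w)}{z-w}\Big|^2d\sigma(z)=\frac16\,c^2(\sigma)<\infty .
\end{equation}

\begin{theorem}[Melnikov \cite{Mel}]\label{t:mel}
There is an absolute $c>0$ with the following property. Let $\nu$ be a measure on a compact set $K$ and let $A>0$. If $\nu(B_r(x))\le Ar$ for all balls and $c^2(\nu)\le A^2\nu(K)$, then $\gamma(K)\ge c\,\nu(K)/A$.
\end{theorem}

\subsection{Beurling--Carleson sets and harmonic measure}\label{ss:domain}
Let $G\subset[-1,1]$ be a Beurling--Carleson set and put
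\[
\Omega:=\big\{s+i\tau:\ |s|<2,\ \tfrac14\operatorname{dist}(s,G)<\tau<2\big\}.
\]
This domain contains $i$ and is bounded by a rectifiable Jordan curve. Moreover, $\partial\Omega\cap\R=G$ and $|\lambda|^2\le8$ on $\overline\Omega$. Let $\psi$ be a conformal map of the unit disc $\mathbb D$ onto $\Omega$ with $\psi(0)=i$; it extends to a homeomorphism of the closures. Let $\ell$ be normalized length on $\partial\mathbb D$, so that $\omega:=\psi_\sharp\ell$ is the harmonic measure of $\Omega$ at $i$.

\begin{lemma}\label{l:harm}
We have $\omega(G)>0$, $\ \omega\restr G\le\pi^{-1}\cL^1$, and
\[
e_G:=\int_{\partial\Omega\setminus G}\log^+\frac1{\operatorname{Im}\lambda}\,d\omega(\lambda)<\infty .
\]
\end{lemma}

The proof is in Appendix \ref{a:harm}. We write $w_G:=(\omega\restr G)/\omega(G)$.

\section{Cauchy transforms with complex slope}\label{s:slope}

Fix a square $Q=[-L,L]^2$, and extend functions on $Q$ by zero. For $\operatorname{Im}\lambda>0$ and $g\in L^2(Q)$, let
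\[
\cC_\lambda g(p):=\int_Q\frac{g(q)}{P_\lambda(p-q)}\,dq .
\]
The kernel is bounded by $C/|p-q|$, locally uniformly in $\lambda$.

\begin{lemma}\label{l:cont}
The operators $\cC_\lambda\colon L^2(Q)\to L^2(\R\times[-L,L])$ extend to a strongly continuous family on $\{\operatorname{Im}\lambda\ge0\}$, with norms at most $4\pi L$.
\end{lemma}

\begin{proof}
Write $\hat g(\xi,y)=\int e^{-i\xi x}g(x,y)\,dx$. For non-real $z$, the Fourier transform of $x\mapsto1/(x+z)$ is $-2\pi i\operatorname{sgn}(\xi)e^{i\xi z}$ where $\xi\operatorname{Im}z>0$, and it vanishes elsewhere. Taking $z=\lambda(y-y')$ gives
\begin{equation}\label{e:fourier}
\widehat{\cC_\lambda g}(\xi,y)=-2\pi i\operatorname{sgn}(\xi)\int_{\{y':\,\xi(y-y')>0\}}e^{i\xi\lambda(y-y')}\,\hat g(\xi,y')\,dy' .
\end{equation}
We use this formula to define $\cC_\lambda$ for real $\lambda$. For $\operatorname{Im}\lambda\ge0$ the exponential has modulus at most one, so the right-hand side is bounded by $2\pi(2L)^{1/2}\|\hat g(\xi,\cdot)\|_2$. Plancherel's theorem and dominated convergence give both claims.
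\end{proof}

At real slopes, the operator is controlled by one projection.

\begin{lemma}\label{l:real}
Let $t\in\R$, and let $F\ge0$ be a bounded Borel function on $Q$ with $P_{t\sharp}(F\cL^2)\le\cL^1$. Then
\[
\|\sqrt F\,\cC_t(\sqrt F g)\|_2\le4\pi\|g\|_2\qquad\text{for all }g\in L^2(Q).
\]
\end{lemma}

\begin{proof}
For any function $k$, put $\tilde k(u,y)=k(u-ty,y)$. This change of variables preserves area, and it multiplies $\hat k$ by $e^{-i\xi ty}$. The hypothesis says that $\int\tilde F(u,y)\,dy\le1$ for a.e.\ $u$.

Let $k=\sqrt Fg$, and set $A(u)=\int|\tilde k(u,y)|\,dy$ and $B(u)=\int\tilde k(u,y)\,dy$. By \eqref{e:fourier},
\[
\widetilde{\cC_tk}(u,y)=-2\pi i\Big(\int_{-\infty}^y\tilde k(u,y')\,dy'-\Pi_-B(u)\Big),
\]
where $\Pi_-$ is the orthogonal projection of $L^2(\R)$ onto negative frequencies. Hence
\[
\int|\cC_tk|^2F\le4\pi^2\int\big(A+|\Pi_-B|\big)^2\,du\le16\pi^2\|A\|_2^2 .
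\]
By Cauchy--Schwarz, $A(u)^2\le\int|\tilde g(u,y)|^2dy$. Thus $\|A\|_2\le\|g\|_2$.
\end{proof}

At non-real slopes, it is controlled by the slope $i$.

\begin{lemma}\label{l:harnack}
Let $h\ge0$ be a bounded Borel function on $Q$, and let $U\colon Q\to\C$ be Borel with $|U|\le1$. If $\tau=\operatorname{Im}\lambda>0$ and $|\lambda|^2\le8$, then
\[
\|\sqrt h\,\cC_\lambda(Uh)\|_2\le405\,\tau^{-2}\,\|\sqrt h\,\cC_ih\|_2 .
\]
\end{lemma}

\begin{proof}
For bounded $k\ge0$ on $Q$, set $S_\lambda(k)=\|\sqrt k\,\cC_\lambda k\|_2$. By \eqref{e:melnikov},
\[
6\,S_\lambda(k)^2=c^2\big(P_{\lambda\sharp}(k\cL^2)\big).
\]
Thus $S_\lambda$ is monotone in $k$ and homogeneous of degree $3/2$. If $v$ is real and $|v|\le1$, writing $vh=(2+v)h-2h$ gives
\[
\|\sqrt h\,\cC_\lambda(vh)\|_2\le S_\lambda((2+v)h)+2S_\lambda(h)\le(\sqrt{27}+2)\,S_\lambda(h).
\]
Applying this to the real and imaginary parts of $U$, we get $\|\sqrt h\,\cC_\lambda(Uh)\|_2\le15\,S_\lambda(h)$.

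The real-linear map $P_\lambda$ has determinant $\tau$ and norm at most $3$, so its smallest singular value is at least $\tau/3$. Since $P_i$ is the identity, \eqref{e:distort} gives $S_\lambda(h)\le27\tau^{-2}S_i(h)$.
\end{proof}

\section{Curvature of geometric means}\label{s:central}

Throughout this section, $G\subset[-1,1]$ is a Beurling--Carleson set, and we use the notation of Subsection \ref{ss:domain}. Constants $C_G$ depend only on $G$. We treat bounded densities first.

\begin{proposition}\label{p:smooth}
Let $F\colon Q\times G\to(0,\infty)$ be a Borel function, bounded above and away from zero, with $P_{t\sharp}(F(\cdot,t)\cL^2)\le\cL^1$ for all $t\in G$. Let $h$ be a Borel function on $Q$ with
\[
0\le h(p)\le\bar F(p):=\exp\int_G\log F(p,t)\,dw_G(t).
\]
Then $c^2(h\cL^2)\le C_G\int h$.
\end{proposition}

\begin{proof}
Let $S=\|\sqrt h\,\cC_ih\|_2$. By \eqref{e:melnikov}, $c^2(h\cL^2)=6S^2<\infty$, and we may assume $S>0$.

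\emph{Step 1: holomorphic weights.} For $p\in Q$ and $\eta\in\partial\mathbb D$, define
\[
v(p,\eta)=\begin{cases}\frac12\log\big(F(p,\psi(\eta))/\bar F(p)\big)&\text{if }\psi(\eta)\in G,\\ 0&\text{otherwise.}\end{cases}
\]
The function $v$ is bounded, and $\int v(p,\eta)\,d\ell(\eta)=0$ by the definition of $\bar F$. Consider the outer functions
\[
U_\zeta(p):=\exp\int_{\partial\mathbb D}\frac{\eta+\zeta}{\eta-\zeta}\,v(p,\eta)\,d\ell(\eta),\qquad\zeta\in\mathbb D .
\]
They are uniformly bounded, Borel in $p$ and holomorphic in $\zeta$, and $U_0\equiv1$. By Fatou's theorem on radial limits and Fubini's theorem, for a.e.\ $\eta$ the limit $U_\eta(p)=\lim_{r\uparrow1}U_{r\eta}(p)$ exists for a.e.\ $p$, and $|U_\eta(p)|=e^{v(p,\eta)}$.

Define
\[
\Psi(\zeta):=\sqrt h\;U_\zeta\;\cC_{\psi(\zeta)}(U_\zeta h)\in L^2(Q),\qquad \varphi(\zeta):=S^{-1}\int_Q\Psi(\zeta)\,\overline{\Psi(0)} .
\]
Then $\Psi(0)=\sqrt h\,\cC_ih$ is a bounded function, and $\varphi(0)=S$. The function $\varphi$ is given by an absolutely convergent integral over $Q\times Q$, so it is holomorphic by Morera's theorem. By Lemma \ref{l:cont} it is bounded. The same lemma and dominated convergence give $\Psi(r\eta)\to\Psi(\eta)$ in $L^2(Q)$ for a.e.\ $\eta$, where $\Psi(\eta)$ is defined by the same formula. Jensen's inequality for bounded holomorphic functions now yields
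\begin{equation}\label{e:jensen}
\log S\le\int_{\partial\mathbb D}\log\|\Psi(\eta)\|_2\,d\ell(\eta).
\end{equation}

\emph{Step 2: the boundary values.} Suppose first that $t=\psi(\eta)\in G$. Then
\[
F_1:=h|U_\eta|^2=hF(\cdot,t)/\bar F\le F(\cdot,t).
\]
We have $U_\eta h=\sqrt{F_1}\,g$ with $g=\sqrt h\,U_\eta/|U_\eta|$. Lemma \ref{l:real}, applied to $F_1$, gives
\[
\|\Psi(\eta)\|_2\le4\pi\|h\|_1^{1/2}.
\]
Suppose next that $\lambda=\psi(\eta)\notin G$. Then $\operatorname{Im}\lambda>0$ and $|U_\eta|=1$, so Lemma \ref{l:harnack} gives
\[
\|\Psi(\eta)\|_2\le405\,(\operatorname{Im}\lambda)^{-2}S .
\]

\emph{Step 3: absorption.} Inserting these bounds into \eqref{e:jensen}, we find
\[
\log S\le\omega(G)\log\big(4\pi\|h\|_1^{1/2}\big)+(1-\omega(G))\log S+\log405+2e_G .
\]
Since $0<S<\infty$, the second term can be moved to the left. By Lemma \ref{l:harm}, we obtain $S\le C_G\|h\|_1^{1/2}$.
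\end{proof}

We can now prove the central theorem.

\begin{theorem}\label{t:central}
Let $\mu$ be a finite measure on $\R^2$ with compact support. Let $f\colon\R^2\times G\to[0,\infty)$ be Borel, and suppose that the measures $\mu_t:=f(\cdot,t)\mu$ satisfy $P_{t\sharp}\mu_t\le\cL^1$ for a.e.\ $t\in G$. Set
\[
b(p):=\exp\int_G\log f(p,t)\,dw_G(t),\qquad\nu:=b\mu .
\]
Then $b$ is defined $\mu$-a.e., $\nu$ is finite, and
\begin{equation}\label{e:central}
\nu(B_r(p))\le3r\quad\text{for all balls},\qquad c^2(\nu)\le C_G\,\nu(\R^2).
\end{equation}
\end{theorem}

\begin{proof}
Since $w_G\ll\cL^1$, we may set $f=0$ on a null Borel set of slopes and assume the hypothesis for all $t\in G$. For every ball,
\[
\mu_t(B_r(p))\le\cL^1\big(P_tB_r(p)\big)\le2\sqrt2\,r .
\]
Hence $\iint f\,dw_G\,d\mu<\infty$, and $b(p)\in[0,\infty)$ is defined for $\mu$-a.e.\ $p$. By Jensen's inequality, $\nu\le\int\mu_t\,dw_G(t)$. This proves the growth bound and the finiteness of $\nu$.

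Choose $L$ so that $\operatorname{supp}\mu\subset[-L+1,L-1]^2$. Let $\phi_\epsilon$ be a standard mollifier supported in $B_\epsilon(0)$, with $\epsilon<1$. On $Q=[-L,L]^2$, put
\[
F(\cdot,t):=\tfrac12\,\mu_t*\phi_\epsilon+\tfrac1{4L},\qquad h:=\tfrac12\,\nu*\phi_\epsilon .
\]
The function $F$ is Borel, bounded, and bounded away from zero. Projection commutes with convolution, so each of its two summands projects under $P_t$ to at most $\frac12\cL^1$.

For fixed $p\in Q$ and $\mu$-a.e.\ $q$, Jensen's inequality gives
\[
b(q)=\bar F(p)\exp\int\log\frac{f(q,t)}{F(p,t)}\,dw_G(t)\le\bar F(p)\int\frac{f(q,t)}{F(p,t)}\,dw_G(t).
\]
Multiplying by $\frac12\phi_\epsilon(p-q)$ and integrating against $d\mu(q)$ yields $h(p)\le\bar F(p)$. Proposition \ref{p:smooth} therefore gives $c^2(\nu*\phi_\epsilon)\le C_G\,\nu(\R^2)$, with $C_G$ independent of $\epsilon$. As $\epsilon\to0$, the threefold products of $\nu*\phi_\epsilon$ converge weakly to that of $\nu$. Lower semicontinuity of $c$ completes the proof.
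\end{proof}

\section{Structure of Federer's integral geometric measure}\label{s:federer}

The measurability of $V\mapsto\mu_V(B)$ is discussed in \cite[2.10.16]{Fed}. We write $\mu_\bullet(B)$ for this function. Put $\kappa(s):=s\,\Phi^{-1}(1/s)$. Since $\Phi^{-1}$ is concave, $\kappa$ is nondecreasing, and $\kappa(s)\to1/a_\Phi$ as $s\to0$.

\begin{lemma}\label{l:lower}
For Borel sets $B\subset\R^n$ and $O\subset\Gr(n,m)$ with $\gamma_{n,m}(O)\le s\le1$,
\[
\frac1{\kappa(s)}\int_O\mu_V(B)\,d\gamma_{n,m}(V)\le\|\mu_\bullet(B)\|_\Phi\le\cI^m_\Phi(B).
\]
\end{lemma}

\begin{proof}
Let $s'=\gamma_{n,m}(O)$, which we may assume positive, and let $c>\|\mu_\bullet(B)\|_\Phi$. By Jensen's inequality,
\[
\Phi\Big(\frac1{cs'}\int_O\mu_V(B)\,d\gamma_{n,m}\Big)\le\frac1{s'}.
\]
So the integral is at most $c\kappa(s')\le c\kappa(s)$, which gives the first inequality.

For the second we follow \cite[Section 5]{Tas1}. Take countable Borel coverings $\mathcal D_k$ of $B$ by sets of diameter at most $1/k$, with $\sum_{D\in\mathcal D_k}\Fav_\Phi(D)\le\cI^m_\Phi(B)+1/k$. For all $V$ and $y$,
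\[
\#(B\cap\pi_V^{-1}(y))\le\liminf_k\sum_{D\in\mathcal D_k}\mathbf 1_{\pi_VD}(y).
\]
Integrate in $y$ and take the norm in $V$. Fatou's lemma and the triangle inequality give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gauge}]
Lemma \ref{l:lower} with $s=1$ gives $\cI^m_1\le\kappa(1)\cI^m_\Phi$, which is the first assertion. Suppose now that $\cI^m_1(E)<\infty$. Then Theorem \ref{t:tasso} applies, and we may take $R\subset E$. It suffices to prove \eqref{e:gauge} for $B\subset R$ and for $B\subset E\setminus R$.

\emph{Step 1: $B\subset R$.} Let $T_x$ be the approximate tangent plane of $R$ at $x$. For Borel $D\subset R$, the area formula gives
\[
\mu_V(D)=\int_DJ_{T_x}(V)\,d\cH^m(x).
\]
In particular, $\cH^m(R)$ is a constant multiple of $\cI^m_1(R)$, and so it is finite. By Minkowski's inequality, $\Fav_\Phi(D)\le\beta_\Phi\cH^m(D)$. Partitioning $B$ into sets of small diameter, we get $\cI^m_\Phi(B)\le\beta_\Phi\cH^m(B)$.

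Conversely, fix $\epsilon>0$. Up to an $\cH^m$-null set, partition $B$ into finitely many Borel sets $D$, on each of which $\sup_V|J_{T_x}(V)-J_W(V)|\le\epsilon$ for some fixed plane $W$. By Lemma \ref{l:lower},
\[
\cI^m_\Phi(D)\ge(\beta_\Phi-\epsilon\|1\|_\Phi)\,\cH^m(D).
\]
Sum over $D$ and let $\epsilon\to0$.

\emph{Step 2: the lower bound for $B\subset E\setminus R$.} Let $\nu=\cI^m_1\restr B$. As in \cite{Tas1}, lift it to the finite measure
\[
\hat\nu(A):=\int\mu_V\big(\{x\in B:(x,V)\in A\}\big)\,d\gamma_{n,m}(V)
\]
on $\R^n\times\Gr(n,m)$, whose first marginal is $\nu$. Consider the Borel set
\[
Y:=\Big\{(x,V):\limsup_{r\to0}r^{-m}\,\nu(\{z:|\pi_V(z-x)|<r\})<\infty\Big\}.
\]
For every $V$, the set $\{x:(x,V)\notin Y\}$ has $\cH^m$-null image under $\pi_V$. Hence $\hat\nu$ is carried by $Y$. On the other hand, $\pi_{V\sharp}\nu$ is singular for a.e.\ $V$ by Theorem \ref{t:tasso}, so $(\nu\otimes\gamma_{n,m})(Y)=0$. Thus the section $Y_x$ is $\gamma_{n,m}$-null for $\nu$-a.e.\ $x$.

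Fix $\epsilon,s\in(0,1)$. By inner regularity, there is a compact set $Z\subset Y\cap(B\times\Gr(n,m))$ with $\hat\nu(Z)\ge\nu(B)-\epsilon$, all of whose sections $Z_x$ are null. Each $Z_x$ lies in an open set of measure at most $s$. By compactness of $Z$, that open set also contains the sections at all nearby points. So there are finitely many disjoint Borel sets $B_j\subset B$ and open sets $O_j$ with $\gamma_{n,m}(O_j)\le s$ and $Z\subset\bigcup_jB_j\times O_j$. By Lemma \ref{l:lower},
\[
\cI^m_1(B)-\epsilon\le\sum_j\int_{O_j}\mu_V(B_j)\,d\gamma_{n,m}\le\kappa(s)\sum_j\cI^m_\Phi(B_j)\le\kappa(s)\,\cI^m_\Phi(B).
\]
Letting $\epsilon\to0$ and then $s\to0$, we get $\cI^m_\Phi(B)\ge a_\Phi\cI^m_1(B)$.

\emph{Step 3: the upper bound for $B\subset E\setminus R$.} If $a_\Phi<\infty$, then $\Phi(t)\le a_\Phi t$. Hence $\|\cdot\|_\Phi\le a_\Phi\|\cdot\|_1$ and $\cI^m_\Phi\le a_\Phi\cI^m_1$. If $a_\Phi=\infty$, only the case $\cI^m_1(B)=0$ needs proof. Then $\Fav_\Phi$ vanishes on all Borel subsets of $B$, so $\cI^m_\Phi(B)=0$.
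\end{proof}

\begin{remark}\label{r:nonlinear}
Suppose that $\Phi$ is not linear and $a_\Phi<\infty$. By convexity, $\Phi(t)<a_\Phi t$ for all $t>0$. Hence $q_\Phi:=\beta_\Phi/\|J_W\|_1<a_\Phi$. If $\cI^m_1(E)<\infty$, then \eqref{e:gauge} gives
\[
\cI^m_1(E\setminus R)=\frac{\cI^m_\Phi(E)-q_\Phi\,\cI^m_1(E)}{a_\Phi-q_\Phi}.
\]
In particular, $E$ is rectifiable up to an $\cI^m_1$-null set exactly when $\cI^m_\Phi(E)=q_\Phi\cI^m_1(E)$.
\end{remark}

\section{Vitushkin's conjecture}\label{s:vit}

\subsection{Single-scale results}

\begin{proof}[Proof of Theorem \ref{t:log}]
Intersect $\Lambda$ with a closed interval of length $\pi/2$ that meets it in positive measure. The result is a Beurling--Carleson set, and $E_\Lambda$ can only grow. After a rotation, we may thus assume $\Lambda\subset[-\pi/4,\pi/4]$. The tangent is bi-Lipschitz on this interval, so $G=\tan\Lambda$ is a Beurling--Carleson set in $[-1,1]$.

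Let $f(x,\tan\theta)=\min\{1,1/\rho_\mu(x,\theta)\}$. By \eqref{e:dens} and \eqref{e:slope}, Theorem \ref{t:central} applies. We have $\log f=-\log^+\rho_\mu$, and $w_G$ has bounded density, so $b>0$ on $E_\Lambda$. The first assertion follows from \eqref{e:central}, and the second from Theorem \ref{t:mel}.
\end{proof}

We prove Theorem \ref{t:GM} in a form that allows any admissible weight.

\begin{proposition}\label{p:interval}
There are absolute constants $c,C_0>0$ and probability measures $w_I\le C_0|I|^{-1}\cL^1\restr I$, for $0<|I|\le\pi/2$, with the following property. If $\mu$ is a finite measure on a compact set $K$ and $f$ is admissible for $\mu$ on $I$, then
\[
\gamma(K)\ge c\,|I|\int_K\exp\Big(\int_I\log f(x,\theta)\,dw_I(\theta)\Big)d\mu(x).
\]
\end{proposition}

\begin{proof}
After a rotation, $I=[-\alpha,\alpha]$. Let $G=[-1,1]$, and put
\[
\tau=\tan\alpha\in[|I|/2,1],\qquad T(x,y)=(x,\tau y),\qquad\theta(t)=\arctan(\tau t).
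\]
Define $w_I:=\theta_\sharp w_G$. Since $dt/d\theta\le2/\tau\le4/|I|$, Lemma \ref{l:harm} gives the bound on $w_I$.

We have $P_t\circ T=P_{\tan\theta(t)}$. By \eqref{e:slope}, Theorem \ref{t:central} applies to the measure $T_\sharp\mu$ and the function $f(T^{-1}p,\theta(t))$. Let $\nu=\exp(\int\log f\,dw_I)\,\mu$. Then $T_\sharp\nu$ satisfies \eqref{e:central} with an absolute constant.

Since $T$ is a contraction, $\nu(B_r(x))\le3r$. The map $T^{-1}$ has determinant $1/\tau$ and smallest singular value $1$, so \eqref{e:distort} gives $c^2(\nu)\le C\tau^{-2}\nu(K)$. Theorem \ref{t:mel}, with $A$ a large absolute multiple of $1/\tau$, gives $\gamma(K)\ge c\tau\nu(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:GM}]
Take $f=1/\rho_\mu$, redefined as $0$ on the null set $\{\rho_\mu=0\}$. It is admissible by \eqref{e:dens}, and \eqref{e:GM} follows. By the inequalities of Jensen and Cauchy--Schwarz, the integral in \eqref{e:GM} is at least
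\[
\int_K\Big(\int_I\rho_\mu\,dw_I\Big)^{-1}d\mu\ \ge\ \frac{\mu(K)^2}{\iint\rho_\mu\,d\mu\,dw_I}\ \ge\ \frac{|I|\,\mu(K)^2}{C_0\int_I\|\pi_{\theta\sharp}\mu\|_2^2\,d\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:entropy}]
By Theorem \ref{t:gauge}, there is a countably $1$-rectifiable Borel set $R\subset K$ with $\cI^1_1(K\setminus R)=0$. Crofton's formula gives
\[
\iint N=\pi\,\cI^1_1(K)=2\,\cH^1(R)\in(0,\infty).
\]
Let $\vartheta(x)\in[0,\pi)$ be the angle of the approximate tangent to $R$ at $x$. Choose an interval $I$ of length $\pi/4$ such that $R'=\{x\in R:\vartheta(x)\in I\}$ has at least a quarter of the length of $R$. Let $\mu=\cH^1\restr R'$.

For $x\in R'$ and $\theta\in I$, we have $J(x,\theta):=|\cos(\theta-\vartheta(x))|\ge1/\sqrt2$. By the area formula, the function $f=J/N(\theta,\pi_\theta x)$ is admissible for $\mu$ on $I$, and
\[
\int_I\int J\log N(\theta,\pi_\theta x)\,d\mu\,d\theta\le\iint N\log N\le8\,\mu(K)\,\mathrm{Ent}(K).
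\]
It follows that $\iint\log(1/f)\,dw_I\,d\mu\le\mu(K)(1+C\,\mathrm{Ent}(K))$. Proposition \ref{p:interval} and Jensen's inequality finish the proof.
\end{proof}

\subsection{A multi-scale result}

\begin{proof}[Proof of Theorem \ref{t:nbhd}]
Fix $\delta\in(0,1/2)$. By assumption, there is $M<\infty$ such that $A=\{\rho_\mu\le M\}$ has positive $\mu\otimes\cL^1$ measure. Apply the Lebesgue density theorem to the sections $A_x=\{\theta:(x,\theta)\in A\}$. It gives an interval $I$, with rational endpoints and $|I|\le\pi/2$, such that
\[
K':=\{x\in K:|A_x\cap I|\ge(1-\delta)|I|\}
\]
has positive $\mu$ measure. Put
\[
\sigma=\frac{\mu\restr K'}{\mu(K')},\qquad\sigma_\theta=\mathbf 1_A(\cdot,\theta)\,\sigma,\qquad M'=1+\frac M{\mu(K')} .
\]
Then $\pi_{\theta\sharp}\sigma_\theta\le M'\cL^1$ and $\sigma\le2|I|^{-1}\int_I\sigma_\theta\,d\theta$. Hence $\sigma(B_s(x))\le4M's$ for all balls.

Fix $r\in(0,1/2)$, and let $u=\sigma*\phi_r$ and $u_\theta=\sigma_\theta*\phi_r$. The probability measure $\sigma^r=u\cL^2$ is carried by $K(r)$, and it satisfies $\sigma^r(B_s(x))\le CM'\min\{s,s^2/r\}$. Let $\varrho=\rho_{\sigma^r}$. In polar coordinates,
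\[
\int_0^\pi\varrho(x,\theta)\,d\theta=\int\frac{d\sigma^r(z)}{|x-z|}\le CM'\log\frac1r .
\]
Therefore, for every $x$,
\begin{equation}\label{e:X}
\int\varrho(x,\theta)\,dw_I(\theta)\le X:=\frac{C_0CM'}{|I|}\log\frac1r .
\end{equation}

On $\{u>0\}$, define
\[
\chi:=\frac{u_\theta}u\in[0,1],\qquad f:=\frac12\Big(\frac\chi{M'}+\frac1\varrho\Big),
\]
and let $f=0$ elsewhere. Each summand, multiplied by $\sigma^r$, projects to at most $\frac12\cL^1$. So $f$ is admissible for $\sigma^r$ on $I$. By the weighted inequality of arithmetic and geometric means,
\[
2f\ge\frac\chi{M'}+\frac{1-\chi}{1+\varrho}\ge\frac1{M'}(1+\varrho)^{-(1-\chi)} .
\]
Moreover,
\[
\iint(1-\chi)\,d\sigma^r\,dw_I=\int w_I(I\setminus A_x)\,d\sigma(x)\le C_0\delta .
\]
Using $\log(1+\varrho)\le\log(1+X)+\varrho/X$ together with \eqref{e:X}, we obtain
\[
\iint\log\frac1f\,dw_I\,d\sigma^r\le\log(2M')+C_0\delta\log(1+X)+1 .
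\]
Proposition \ref{p:interval} and Jensen's inequality now give
\[
\gamma(K(r))\ge\frac{c\,|I|}{2eM'}\,(1+X)^{-C_0\delta}.
\]
The interval $I$ and the constant $M'$ do not depend on $r$. Choosing $\delta\le\varepsilon/C_0$ proves the theorem.
\end{proof}

\begin{remark}\label{r:cantor}
Let $K=\bigcap_kK_k$ be the corner Cantor set in which $K_k$ consists of $4^k$ squares of side $r_k=4^{-k}(k+1)^a$, where $0<a<1/2$. This set has non-$\sigma$-finite length. By \cite{MTV},
\[
\gamma(K_k)\approx\Big(\sum_{j\le k}(4^jr_j)^{-2}\Big)^{-1/2}\approx k^{a-1/2}.
\]
Nine translates of $K_k$ cover $K(r_k)$, so semiadditivity \cite{Tol1} gives $\gamma(K(r_k))\le C(\log(1/r_k))^{a-1/2}$. By Theorem \ref{t:nbhd}, every finite measure on $K$ projects singularly in almost every direction. This does not decide whether $\Fav(K)=0$, a question discussed in \cite{CDD}.
\end{remark}

\appendix

\section{Proof of Lemma \ref{l:harm}}\label{a:harm}

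By the theorem of F.\ and M.\ Riesz (see \cite[Chapter VI]{GM}), harmonic measure and length have the same null sets on a rectifiable Jordan curve. Hence $\omega(G)>0$.

For an open set $O\subset\R$, let $H_O$ be the Poisson integral of $\mathbf 1_O$ in the upper half-plane $\mathbb H$. It is bounded, nonnegative and harmonic, and it extends continuously to $O$ with value $1$. Therefore
\begin{equation}\label{e:poisson}
\int_{\partial\Omega\cap(\mathbb H\cup O)}H_O\,d\omega\le H_O(i)\le\frac{|O|}\pi .
\end{equation}
In particular $\omega(G\cap O)\le|O|/\pi$, and outer regularity gives $\omega\restr G\le\pi^{-1}\cL^1$.

Write $d=\operatorname{dist}(\cdot,G)$. For $0<\epsilon\le1/4$, let $O_\epsilon=\{0<d<5\epsilon\}$. A point $s+i\tau\in\partial\Omega$ with $0<\tau<\epsilon$ lies on the lower boundary, so $d(s)=4\tau$. Then $(s-\tau,s+\tau)\subset O_\epsilon$, and so $H_{O_\epsilon}(s+i\tau)\ge1/2$. By \eqref{e:poisson},
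\[
\omega(\{0<\operatorname{Im}\lambda<\epsilon\})\le\frac2\pi\,|O_\epsilon| .
\]
Integrating against $d\epsilon/\epsilon$, we get
\[
e_G\le\log4+\frac2\pi\int_{\R\setminus G}\log^+\frac5{4d(s)}\,ds .
\]
The two unbounded components of $\R\setminus G$ contribute a constant. Each bounded component $J$ contributes at most $C|J|(1+\log^+(1/|J|))$. The sum is finite because $G$ is a Beurling--Carleson set. \qed

\begin{thebibliography}{99}
\bibitem{ABK} E.~V. Arbuzov, A.~L. Bukhgeim, S.~G. Kazantsev, \emph{Two-dimensional tomography problems and the theory of A-analytic functions}, Siberian Adv. Math. 8 (1998).
\bibitem{Cal} A.~P. Calder\'on, \emph{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. USA 74 (1977).
\bibitem{Car} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. 87 (1952).
\bibitem{CDD} A. Chang, D. D\k{a}browski, G. Del Nin, \emph{Favard length of non-homogeneous random disc-like Cantor sets}, arXiv:2609.33557.
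\bibitem{CT} A. Chang, X. Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. 22 (2020), 4121--4159.
\bibitem{Dab} D. D\k{a}browski, \emph{Favard length and quantitative rectifiability}, arXiv:2408.03919.
\bibitem{DV} D. D\k{a}browski, M. Villa, \emph{Analytic capacity and dimension of sets with plenty of big projections}, Trans. Amer. Math. Soc. (2025).
\bibitem{Dav} G. David, \emph{Unrectifiable 1-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana 14 (1998).
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GM} J.~B. Garnett, D.~E. Marshall, \emph{Harmonic measure}, Cambridge Univ. Press, 2005.
\bibitem{GS} C. Goffman, J. Serrin, \emph{Sublinear functions of measures and variational integrals}, Duke Math. J. 31 (1964).
\bibitem{JM} P.~W. Jones, T. Murai, \emph{Positive analytic capacity but zero Buffon needle probability}, Pacific J. Math. 133 (1988).
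\bibitem{Khr} S.~V. Khrushchev, \emph{The problem of simultaneous approximation and of removal of the singularities of Cauchy type integrals}, Trudy Mat. Inst. Steklov. 130 (1978).
\bibitem{MTV} J. Mateu, X. Tolsa, J. Verdera, \emph{The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem}, J. Amer. Math. Soc. 16 (2003).
\bibitem{Mat1} P. Mattila, \emph{An example illustrating integralgeometric measures}, Amer. J. Math. 108 (1986).
\bibitem{Mat2} P. Mattila, \emph{Smooth maps, null-sets for integralgeometric measure and analytic capacity}, Ann. of Math. 123 (1986).
\bibitem{Mat3} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.
\bibitem{Mel} M.~S. Melnikov, \emph{Analytic capacity: discrete approach and curvature of measure}, Sb. Math. 186 (1995), 827--846.
\bibitem{MV} M.~S. Melnikov, J. Verdera, \emph{A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs}, Internat. Math. Res. Notices (1995).
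\bibitem{Nov} R.~G. Novikov, \emph{An inversion formula for the attenuated X-ray transformation}, Ark. Mat. 40 (2002).
\bibitem{Orp} T. Orponen, \emph{Plenty of big projections imply big pieces of Lipschitz graphs}, Invent. Math. 226 (2021).
\bibitem{Ste} E.~M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. 83 (1956).
\bibitem{Tas1} E. Tasso, \emph{Rectifiability of a class of integral geometric measures and applications}, arXiv:2206.14044.
\bibitem{Tas2} E. Tasso, \emph{Besicovitch-Federer projection theorem for measures}, arXiv:2511.12636.
\bibitem{Tol1} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003).
\bibitem{Tol2} X. Tolsa, \emph{Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.
\end{thebibliography}

\end{document}
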